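\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}

\title[Universal quantum groups, ideals and centers]
{Universal Quantum Groups Act Trivially on the Ideals and Centers of Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the universal compact quantum groups $A_u(Q)$ and $A_o(F)$, for
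matrices of size at least three, cannot move the points of any operator algebra
on which they act. Nothing is assumed about the algebra or about its fixed point
subalgebra.

More precisely, we show that:
(1) for every reduced action on a $C^*$-algebra, all closed ideals are invariant;
(2) every action on a von Neumann algebra fixes the center pointwise;
(3) in the Kac case, all tracial states are invariant and the flow of weights is
fixed as well;
(4) for every action of the dual quantum group, all ideals of the reduced crossed
product are induced, a property that no non-trivial discrete group has.
We apply these results to the types of the factors that admit ergodic actions.
\end{abstract}

\maketitle

\section{Introduction}

An action of a compact group on an operator algebra has a geometric part. The
group permutes the primitive ideals of a $C^*$-algebra and acts on the center of
a von Neumann algebra, and on each orbit the action is induced from a closed
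subgroup. For ergodic actions, which live on finite algebras \cite{HLS}, this
geometric part is often all there is: Wassermann \cite{Was} showed that each
ergodic action of $SU(2)$ is induced from an action on a matrix algebra.
Wang \cite{Wang} found that the universal quantum groups of \cite{VDW} are
different. He constructed ergodic actions of $A_u(Q)$ on UHF algebras, on Cuntz
algebras and on injective factors of types II and III. He asked whether type
III$_0$ can occur, and whether a quantum group that is not of Kac type can act
ergodically on the hyperfinite II$_1$ factor $R$. He also proposed to study the
operator algebras of the quotient spaces of the universal quantum groups.

In Wang's actions of $A_u(Q)$ the geometric part is absent, since the algebras
are simple or are factors. The same has been observed in other particular cases.
For the action of the quantum group on itself, simplicity is due to Banica
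\cite{Ba2} and factoriality to De Commer, Freslon and Yamashita \cite{DFY} in the
case of $A_u(Q)$. For $A_o(F)$, Vaes and Vergnioux \cite{VV} proved factoriality
when $\sqrt5\|F\|^2\le\Tr(F^*F)$ and simplicity when $8\|F\|^8\le3\Tr(F^*F)$, and
expected these conditions to be superfluous. Freslon, Taipe and Wang \cite{FTW}
showed that $A_o(n)$, $n\ge3$, has no non-trivial action on a classical compact
space. On the other hand, the ergodic actions of $A_o(F)$ alone are classified by
a large family of weighted graphs \cite{DY}, and the actions with a non-trivial
fixed point algebra are not classified at all.

The purpose of this paper is to show that the geometric part is absent from
\emph{every} action. Let $G$ be $A_u(Q)$ or $A_o(F)$, where the matrix has size at
least three and is otherwise unrestricted. We prove that each closed ideal of a
$C^*$-algebra with a reduced action of $G$ is invariant
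(Theorem~\ref{ideals}), and that each action of $G$ on a von Neumann algebra is
trivial on the center (Theorem~\ref{center}). If $G$ is of Kac type, then each
tracial state is invariant (Theorem~\ref{traces}), and the flow of weights of the
algebra is a quotient of that of the fixed point algebra (Theorem~\ref{flow}).
So a symmetry of this kind cannot be broken by passing to a quotient or to a
central summand.

By duality this is a statement about crossed products. For an arbitrary action of
the discrete quantum group $\widehat G$, the ideals of the reduced crossed product
are exactly those induced by invariant ideals, and the center of the von Neumann
crossed product lies in the original algebra (Corollary~\ref{crossed}). For
discrete groups such conclusions require hypotheses on the stabilizers or on the
algebra; see \cite{BKKO,BK}. Here none are needed. The simplest special case of
our theorems is that of ergodic actions, and it removes the conditions in
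\cite{VV} for simplicity and factoriality. We also obtain negative answers, within
the class of these quantum groups, to Wang's question about $R$ and, in the Kac
case, to his question about type III$_0$. We have not been able to exclude type
III$_0$ outside the Kac case.

Our method is an averaging in the tradition of Powers \cite{Pow}, which was
adapted to quantum groups in \cite{Ba2,VV}. We average with spectral elements of
the algebra acted upon. To do so for all $Q$ and $F$, we put different weights on
the two ends of a long irreducible representation. The analysis then reduces to
partial traces of Jones--Wenzl projections. Such partial traces were estimated
in the Kac case by Freslon and Vergnioux \cite{FV}, and the operators involved
belong to the Toeplitz algebras studied by Habbestad and Neshveyev \cite{HN}. We
treat them by a Doeblin argument, using aperiodic words in the manner of Cuntz
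\cite{Cu}.

The paper is arranged as follows. In \S\ref{prelim} we collect what is needed
about representations and actions. The partial traces are estimated in
\S\ref{partial}, and the averaging inequalities are derived from them in
\S\ref{average}. In \S\ref{local} we localize an arbitrary action at a pure state
of its fixed point algebra. The main theorems are proved in \S\ref{main}. In the
last section, \S\ref{types}, we discuss the flow of weights and the types of
factors.

\section{Representations and actions of $A_u(Q)$ and $A_o(F)$}\label{prelim}

Throughout, $G$ is either $A_u(Q)$ with $Q\in GL(n,\C)$ positive, or $A_o(F)$ with
$F\in GL(n,\C)$ and $F\bar F=\pm1$, and \emph{always $n\ge3$}. The groups
$A_o(Q)$ of \cite{Wang} form the case $F\bar F=1$. We write $h$ for the Haar state
and $C_r(G)$ for the reduced $C^*$-algebra. The symbols $c,C$ denote positive
constants that depend only on $G$ and may change from line to line.

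We recall the representation theory from \cite{Ba1,Ba2}. There are two letters
$a,\bar a$ for $A_u(Q)$, and one letter $a=\bar a$ for $A_o(F)$. Each letter has
an $n$-dimensional representation space $H_a$ and an antilinear bijection
$J_a:H_a\to H_{\bar a}$, such that $J_{\bar a}J_a=\pm1$ and
$\Omega_a=\sum_ie_i\ot J_ae_i$ is invariant. The operator $\rho_a=J_a^*J_a$ satisfies
\[
\Tr\rho_a=\Tr\rho_a^{-1}=\delta=q+q^{-1}\ge3,\qquad 0<q<1 .
\]
The quantum group is of Kac type exactly when $\rho_a=1$.

For a word $w$, let $H_w$ and $\rho_w$ be the tensor products of the $H_a$ and the
$\rho_a$ over its letters. Let $\bar w$ be the reversed word with conjugated
letters, and let $\Omega_w\in H_w\ot H_{\bar w}$ be obtained by nesting the
$\Omega_a$. Let $V_w\subset H_w$ be the subspace annihilated by contraction with
$\Omega_a$ at each place where $a$ is followed by $\bar a$. The projection $P_w$
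onto $V_w$ commutes with $\rho_w$, and we put $d_w=\Tr(\rho_wP_w)$. The $V_w$
carry the irreducible representations $u^w$ of $G$, each exactly once. If $w$ is
cut into maximal alternating blocks, of lengths $m_i$, then $P_w$ is the tensor
product of the corresponding Jones--Wenzl projections, and $d_w=\prod[m_i+1]$,
where $[m]=(q^{-m}-q^m)/(q^{-1}-q)$. Consequently
\begin{equation}\label{dims}
q^{-1}\le d_{aw}/d_w,\ d_{wa}/d_w\le\delta,\qquad c\,d_xd_y\le d_{xy}\le d_xd_y .
\end{equation}

\begin{Proposition}\label{facts}
(1). For all words $z,y,t$, the intertwiner
\[
T=(P_{zy}\ot P_{\bar yt})(1\ot\Omega_y\ot1):V_{zt}\longrightarrow V_{zy}\ot V_{\bar yt}
\]
satisfies $T^*T=\vartheta1$ with $c\,d_y\le\vartheta\le d_y$. If $z$ is empty,
then $\vartheta=d_{\bar yt}/d_t$. Each $V_s\ot V_w$ is the direct sum of the ranges
of these maps, over all factorizations $s=zy$, $w=\bar yt$.

(2). $\|(P_{xy}\ot1)(1\ot P_{yz})-P_{xyz}\|\le Cq^{|y|}$.

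(3). A partial trace of an intertwiner is an intertwiner, if it is taken with the
weight $\rho$ on the right or with the weight $\rho^{-1}$ on the left. For an
isometric intertwiner $\iota:V_t\to V_s\ot V_w$ we have
$(\Tr(\rho_s^{-1}\,\cdot\,)\ot\id)(\iota\iota^*)=d_t/d_w$.
\end{Proposition}

These facts are known. Part (3) is in the preliminaries of \cite{VV}. Parts (1)
and (2) concern one alternating block at a time, and are therefore statements
about the Temperley--Lieb category. There (2) is \cite[Lemma A.1]{VV}. The
constant in (1) is given by the theta-net formula (see \cite{BC})
\[
\vartheta=\frac{[i]!\,[j]!\,[m]!\,[i+j+m+1]!}{[i+m]!\,[j+m]!\,[i+j+1]!},
\qquad i=|z|,\ j=|t|,\ m=|y|,
\]
which lies between two fixed multiples of $q^{-m}$.

Let $\kappa=\max(\|\rho_a\|,\|\rho_a^{-1}\|)$ and $\gamma=q\kappa$. The next lemma
depends on the assumption $n\ge3$.

\begin{Lemma}\label{gap}
We have $\gamma<1-q^2$. For a unit vector $f\in H_a$ and $\theta\in V_w$, both
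$\|P_{aw}(f\ot\theta)\|^2$ and $\|P_{wa}(\theta\ot f)\|^2$ are at least
$(1-\gamma)\|\theta\|^2$.
\end{Lemma}

\begin{proof}
Remove one eigenvalue of $\rho_a^{\pm1}$. The sum of the others, multiplied by the
sum of their inverses, is at least $(n-1)^2\ge4$. Hence $\kappa\le\delta-4/\delta$,
and $1-\gamma\ge q^2(3-q^2)/(1+q^2)>q^2$.

If $w$ does not begin with $\bar a$, then $f\ot\theta\in V_{aw}$. If $w=\bar at$,
then by Proposition~\ref{facts}(1) the component of $f\ot\theta$ orthogonal to
$V_{aw}$ has squared norm
\[
(d_t/d_w)\,\|(\Omega_a^*\ot1)(f\ot\theta)\|^2\le q\kappa\|\theta\|^2 .
\]
The other inequality is symmetric.
\end{proof}

\begin{Definition}
A {\bf reduced action} of $G$ on a $C^*$-algebra $A$ is an injective
$*$-homomorphism $\alpha:A\to A\ot C_r(G)$ which is coassociative and for which
$\alpha(A)(1\ot C_r(G))$ is total in $A\ot C_r(G)$. An {\bf action} on a von
Neumann algebra $M$ is a coassociative, injective, unital, normal
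$*$-homomorphism $M\to M\bar\ot L^\infty(G)$.
\end{Definition}

In both cases $E=(\id\ot h)\alpha$ is a faithful conditional expectation onto the
fixed point algebra, denoted by $A^G$ or $M^G$. A \emph{multiplet of type $s$} is a
family $v=(v_j)$, indexed by an orthonormal basis of $V_s$, with
$\alpha(v_j)=\sum_iv_i\ot u^s_{ij}$. We always use a basis of eigenvectors of
$\rho_s$, with eigenvalues $\rho_j$. Let $\cE_s$ be the space of multiplets of type
$s$, let $\cA_s$ be the span of their entries, and let $\cA=\bigoplus_s\cA_s$. This
is a $*$-algebra, dense in $A$, respectively weakly dense in $M$. The elements
\[
\ell(v)=\sum_jv_jv_j^*,\qquad r(v)=\sum_j\rho_j^{-1}v_j^*v_j
\]
are fixed. The orthogonality relations \cite{Wor} give, for $v,v'\in\cE_s$,
\begin{equation}\label{orth}
E(v_iv_j'^*)=\frac{\delta_{ij}\rho_j}{d_s}\sum_lv_lv_l'^*,\qquad
E(v_j'^*v_i)=\frac{\delta_{ij}}{d_s}\sum_l\rho_l^{-1}v_l'^*v_l ,
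\end{equation}
and these expectations vanish when the types differ.

The polar part of the conjugation is an antiunitary $V_s\to V_{\bar s}$. It reverses
the order of the letters and turns each $\rho_a$ into $\rho_{\bar a}^{-1}$. In the
basis that it provides, $(\rho_j^{-1/2}v_j^*)$ is a multiplet of type $\bar s$, for
which the values of $\ell$ and $r$ are interchanged.

\section{Partial traces of Jones--Wenzl projections}\label{partial}

In this section we show that a partial trace over many letters, taken on the left
with the weight $\rho$, forgets what an operator does to the first few letters.
This is not the weight of Proposition~\ref{facts}(3), and the result is false for
$n=2$.

Call a vector $\sigma=f_1\ot\cdots\ot f_m\in V_y$, with all $f_i$ of norm one, a
\emph{spacer}. Thus each $f_{i+1}$ is subject to at most one linear condition,
determined by $f_i$. Since $n\ge3$, we are free to impose one more. Below, $P$
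denotes $P_w$ for whichever word $w$ is relevant.

\begin{Lemma}\label{spacer}
There is $c_1>0$ such that, for every spacer $\sigma$ and all $\theta\in V_x$,
\[
\|P(\theta\ot\sigma)\|\ge c_1\|\theta\|,\qquad \|P(\sigma\ot\theta)\|\ge c_1\|\theta\| .
\]
If $\sigma=\sigma_1\ot\sigma_2\ot\sigma_3$, where $\sigma_1$ and $\sigma_3$ have
length $m$, then for $\theta\in V_x$ and $\eta\in V_t$,
\begin{equation}\label{split}
\|P(\theta\ot\sigma\ot\eta)-P(\theta\ot\sigma_1)\ot\sigma_2\ot P(\sigma_3\ot\eta)\|
\le Cq^m\|\theta\|\,\|\eta\| .
\end{equation}
\end{Lemma}

\begin{proof}
For a spacer of length $m$, Lemma~\ref{gap} gives the lower bound
$(1-\gamma)^{m/2}\|\theta\|$. Let $\sigma=\sigma'\ot\sigma''$ with $\sigma'$ of length
$m$. By Proposition~\ref{facts}(2), $P(\theta\ot\sigma)$ is within
$Cq^m\|\theta\|$ of $P(\theta\ot\sigma')\ot\sigma''$. As $(1-\gamma)^{1/2}>q$, we can
fix $m$ with $(1-\gamma)^{m/2}\ge2Cq^m$. This gives the first inequality for all
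lengths, and the second is symmetric. Finally, (\ref{split}) follows by applying
Proposition~\ref{facts}(2) twice, with the overlaps at $\sigma_1$ and at $\sigma_3$.
\end{proof}

Let $\cF=\bigoplus_wV_w$. For a word $y$ we define a completely positive map
$Z_y:B(\cF)\to B(\cF)$ as follows. Compress $Y$ to
$\bigoplus_tV_{yt}\subset V_y\ot\cF$, extend it by zero, and put
\[
Z_y(Y)=d_y^{-1}\,(\Tr(\rho_y\,\cdot\,)\ot\id)(Y).
\]
For $\Xi:H_x\to H_{x'}$, let $[\Xi]\in B(\cF)$ be the operator which is
$P_{x't}(\Xi\ot1)$ on each $V_{xt}$ and zero on the remaining summands. It sends
different summands to different summands, so its norm is the supremum of the norms
of its blocks. We shall use this remark for similar operators without further
comment.

\begin{Proposition}\label{forget}
(1). There is $c_2>0$ such that $c_2\le Z_y(1)\le1$ for all $y$.

(2). Let $x=x'z$ be a non-empty word, let $\xi\in V_x$, and define
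$\Xi:H_{\bar z}\to H_{x'}$ by $\Xi\theta=(1\ot\Omega_z^*)(\xi\ot\theta)$. Then
$\|Z_y([\Xi])\|\to0$ as $|y|\to\infty$.
\end{Proposition}

\begin{proof}
Let $y_1,y_2$ be words and let $\sigma\in V_{y_2}$ be a spacer. Let $\theta$ run over
an orthonormal eigenbasis of $\rho_{y_1}$ in $V_{y_1}$, with eigenvalues
$\rho_\theta$. Put $S_\theta\eta=P(\theta\ot\sigma\ot\eta)$ and
\[
\Phi(Y)=d_{y_1}^{-1}\sum_\theta\rho_\theta\,S_\theta^*YS_\theta .
\]
Since $\rho_{y_2}\ge\kappa^{-|y_2|}\sigma\sigma^*$, we have
\begin{equation}\label{minor}
Z_{y_1y_2}(Y)\ge(\kappa\delta)^{-|y_2|}\,\Phi(Y)\qquad\text{for }Y\ge0 .
\end{equation}
By Lemma~\ref{spacer}, $\Phi(1)\ge c_1^4/2$ as soon as $|y_2|\ge2m_1$, for a fixed
$m_1$.

(1). The upper bound is clear. For the lower bound apply (\ref{minor}), taking for
$y_2$ the last $2m_1$ letters of $y$. If $y$ is shorter than that, take $y_2=y$ and
use the first part of Lemma~\ref{spacer}.

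(2). We may assume $\|\Xi\|\le1$. Let $l=|x|$ and $k=\big||x'|-|z|\big|$. Let $y$
have length $L$. We may assume that $[\Xi]$ has a non-zero block between two words
that begin with $y$, for otherwise $Z_y([\Xi])=0$. Then the $i$th and $(i+k)$th
letters of $y$ agree for $l<i\le L-k$.

Let $Y$ be the real or the imaginary part of $[\Xi]$. For $0\le N\le L$, write
$y=y_0y'$ with $|y_0|=N$. Let $X_N$ and $D_N$ be the compressions of $Z_{y_0}(Y)$
and $Z_{y_0}(1)$ to $\bigoplus_tV_{y't}$. Let $[\mu_N^-,\mu_N^+]\subset[-1,1]$ be the
smallest interval with
\[
\mu_N^-D_N\le X_N\le\mu_N^+D_N ,
\]
and let $o_N$ be its length. For $N<N'$, the pair $(X_{N'},D_{N'})$ is obtained from
$(X_N,D_N)$ by applying $Z_{y''}$, where $y''$ consists of the next $N'-N$ letters,
and multiplying by a number that is at least $1$. So the intervals decrease. We show
that they shrink to a point.

Fix $m\ge m_1$ and suppose that $N+3m+2l+1\le L$. We first approximate $X_N$ by
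operators acting on few letters. Consider a block $P_{w'}(\Xi\ot1)P_w$. Write
$w=w_1t$ and $w'=w_1't$ with $|w_1|=N+m+l$. By Proposition~\ref{facts}(2), the block
is within $Cq^m$ of
\[
(1_N\ot P)\,\big(P_{w_1'}(\Xi\ot1)P_{w_1}\ot1\big)\,(1_N\ot P),
\]
where $1_N$ is the identity on the first $N$ letters. Take the partial trace over
these letters. We find that $Z_{y_0}([\Xi])$ is, on our subspace, within $Cq^m$ of
$[\Xi']$, for a contraction $\Xi'$ from $m+l$ letters to $m+l\pm k$ letters. The
same holds for $\Xi^*$, and for $D_N$ with $k$ replaced by $0$.

Let $y_1$ be the first $m+l$ letters of $y'$, and let $y_2$ be the next $2m+k+1$
letters. Choose a spacer $\sigma=\sigma_1\ot\sigma_2\ot\sigma_3$ in $V_{y_2}$ with
$\sigma_2$ of length $k+1$. If $k>0$, choose it so that the first and the last
factor of $\sigma_2$ are orthogonal. By (\ref{split}), we may replace $S_\theta\eta$
by
\[
\theta'\ot\sigma_2\ot S\eta,\qquad \theta'=P(\theta\ot\sigma_1),\quad
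S\eta=P(\sigma_3\ot\eta),
\]
at the cost of an error $Cq^m$. Pair two such vectors, with the same $\theta$,
through $\Xi'\ot1$. If $\Xi'$ changes the number of letters by $\pm k\neq0$, then
the two ends of $\sigma_2$ are paired with each other, and the result is $0$. If it
does not change the number of letters, the result is
$\langle(\Xi'\ot1)\theta',\theta'\rangle\langle S\eta,S\eta'\rangle$. Hence the
positive operators $Y_+=\mu_N^+D_N-X_N$ and $Y_-=X_N-\mu_N^-D_N$ satisfy
\[
\|\Phi(Y_\pm)-a_\pm S^*S\|\le Cq^m
\]
for some real numbers $a_\pm$. Here $c_1^2\le S^*S\le1$ by Lemma~\ref{spacer}.

Now $Y_++Y_-=o_ND_N\ge c_2o_N$, so that $\Phi(Y_+)+\Phi(Y_-)\ge c\,o_N$. Therefore
one of the numbers $a_\pm$ is at least $c\,o_N-Cq^m$, and for that sign
$\Phi(Y_\pm)\ge c_3o_N-C_3q^m$. The constants $c_3,C_3>0$ do not depend on $m$.

Given $\varepsilon>0$, choose $m$ with $C_3q^m\le c_3\varepsilon/2$, and put
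$N'=N+|y_1y_2|$. If $o_N\ge\varepsilon$, then (\ref{minor}) and $D_{N'}\le1$ give
\[
o_{N'}\le o_N-(\kappa\delta)^{-(2m+k+1)}c_3\varepsilon/2 .
\]
This can happen only a bounded number of times. So $o_L<\varepsilon$ whenever $L$
is large enough, uniformly in $y$.

We have shown that $\|Z_y([\Xi])-a_yZ_y(1)\|\to0$ for suitable scalars $a_y$. To
find them, look at the one-dimensional block belonging to the empty word. There
$Z_y(1)$ equals $1$. The value of $Z_y([\Xi])$ there depends linearly on $\xi$. It
is either zero or the right partial trace of an intertwiner $V_x\ot V_y\to V_y$. By
Proposition~\ref{facts}(3) it is an invariant functional on $V_x$, and so it is zero
in either case. Thus $a_y\to0$.
\end{proof}

\section{Averaging by long multiplets}\label{average}

We now pass to inequalities that hold in every algebra with a reduced action, with
constants that do not depend on the algebra.

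Let $v$ be a multiplet of type $s$, and fix a factorization $s=s_1s_2$. Let $g$ be
the compression of $1\ot\rho_{s_2}^{-2}$ to $V_s$. It commutes with $\rho_s$. Define
the completely positive map
\[
\Theta(b)=\sum_{i,j}g_{ij}\,v_i\,b\,v_j^* .
\]
In the Kac case $g=1$. In general, the weight on $s_2$ makes
Proposition~\ref{forget} applicable, while the absence of a weight on $s_1$ keeps
$\Theta(1)$ bounded.

\begin{Proposition}\label{avg}
There are constants $c,C>0$ and, for each non-empty word $x$, a sequence
$\varepsilon_x(k)\to0$, all depending only on $G$, with the following properties.
Let $A$ carry a reduced action. Let $v$ be as above, with $\|\ell(v)\|\le1$ and
$\|r(v)\|\le\lambda$, and put $\beta=\lambda\,d_{s_2}/d_{s_1}$. Then

(1). $\|\Theta(1)\|\le C(1+\beta)$;

(2). if $\beta\le1$, then $\Theta(1)\ge c\,\ell(v)-C\beta^{1/2}$;

(3). if $\beta\le1$, and $v'$ is a multiplet of type $x$ with $\|\ell(v')\|\le1$,
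then $\|\Theta(v'_j)\|\le\varepsilon_x(|s_2|)$ for all $j$.
\end{Proposition}

\begin{proof}
Represent $A$ faithfully on a Hilbert space $\mathcal H$. As $\alpha$ is injective,
we may compute in $\cK=\mathcal H\ot L^2(G)$. Identify the vector
$u^w_{ij}\in L^2(G)$ with $(d_w\rho_i)^{-1/2}\,\bar e_i\ot e_j$. Then
$\cK=\bigoplus_w\cK_w\ot V_w$, where $\cK_w=\mathcal H\ot\overline{V_w}$.

Matrix coefficients are multiplied by decomposing tensor products. Hence the block
of $\alpha(v_j)$ from $w$ to $t$ vanishes unless there is an isometric intertwiner
$\iota:V_t\to V_s\ot V_w$, and it then has the form
\begin{equation}\label{block}
K_{tw}\ot\iota^*(e_j\ot\,\cdot\,),
\end{equation}
with $K_{tw}:\cK_w\to\cK_t$ independent of $j$. The operator
\[
W=\sum_je_j\ot\alpha(v_j)^*:\cK\longrightarrow V_s\ot\cK\subset H_s\ot\cK
\]
has the blocks $K_{tw}^*\ot\iota$, and $W^*W=\ell(v)\ot1$. So $\|K_{tw}\|\le1$. Next
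compress $\sum_j\rho_j^{-1}\alpha(v_j)^*\alpha(v_j)=r(v)\ot1$ to the summand $w$,
and keep only the term that passes through $t$. By Proposition~\ref{facts}(3) this
gives $\|K_{tw}\|^2\le\lambda d_w/d_t$.

Put $k=|s_2|$. For $0\le i\le|s|$, write $s=z_iy_i$ with $|y_i|=i$, and let $W_i$ be
the sum of the blocks of $W$ from $z_it$ to $\bar y_it$, over all $t$. Then
$W=\sum_iW_i$ and $\|W_i\|^2\le\min(1,C\lambda d_{y_i}/d_{z_i})$. By (\ref{dims}),
\begin{equation}\label{Wi}
\|W_i\|\le C\beta^{1/2}q^{k-i}\quad(i\le k),\qquad
\|W_i\|\le C\beta^{1/4}\delta^{(i-k)/2}\quad(i>k).
\end{equation}
The second bound is the geometric mean of $1$ and $C\beta^{1/2}\delta^{i-k}$.

For $j\le k$ consider the isometries
\[
\iota_t=(d_t/d_{\bar y_jt})^{1/2}(1\ot P_{\bar y_jt})(\Omega_{y_j}\ot\,\cdot\,):
V_t\longrightarrow H_{y_j}\ot V_{\bar y_jt}.
\]
Let $E_j$ be the projection of $H_s\ot\cK$ onto
$\bigoplus_tH_{z_j}\ot\cK_{\bar y_jt}\ot\iota_t(V_t)$. Then
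$1=E_0\ge E_1\ge\cdots\ge E_k$. Since
$\Omega_y^*(\rho_y^{-2}\ot Y)\Omega_y=\Tr(\rho_{\bar y}Y)$, we have, block by block,
\begin{equation}\label{compress}
\iota_{t'}^*(\rho_{y_j}^{-2}\ot Y)\,\iota_t=n_{t'}n_t\,Z_{\bar y_j}(Y)_{t't},
\qquad n_t=(d_{\bar y_j}d_t/d_{\bar y_jt})^{1/2}\in[1,C].
\end{equation}
In particular, Proposition~\ref{forget}(1) gives
\begin{equation}\label{flat}
c\,E_j\le E_j\,\rho_{y_j}^{-2}\,E_j\le C\,E_j .
\end{equation}

We claim that the range of $W$ lies almost inside that of $E_j$. Let $i\ge j$. By
Proposition~\ref{facts}(1), the isometry $\iota$ in a block of $W_i$ is of the form
$(P_s\ot1)\iota'$, where
\[
\iota'=\vartheta^{-1/2}(1\ot P_{\bar y_it})(1\ot\Omega_{y_i}\ot1),\qquad\|\iota'\|\le C.
\]
The range of $\iota'$ is fixed by $E_j$ and by $1\ot P_{y_i}$. By
Proposition~\ref{facts}(2), $\iota$ is therefore within $Cq^{i-j}$ of
$(P_{z_j}\ot1)\iota'$, whose range is still fixed by $E_j$. Thus
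$\|(1-E_j)W_i\|\le Cq^{i-j}\|W_i\|$ for $i\ge j$. For $i<j$ we use the bound
$\|W_i\|$. Summing over $i$ with the help of (\ref{Wi}) and of $q\delta^{1/2}<1$, we
obtain
\begin{equation}\label{almost}
\|(1-E_j)W\|\le C\,(k-j+1)\,q^{k-j}\,\beta',\qquad \beta'=\beta^{1/4}+\beta^{1/2}.
\end{equation}

Let $\Gamma=1\ot\rho_{s_2}^{-1}$, acting on $H_s$, so that
\[
\alpha(\Theta(b))=(\Gamma W)^*(1\ot\alpha(b))(\Gamma W).
\]
By (\ref{flat}), $\|\Gamma E_j\|\le C\kappa^{k-j}$. Since
$1-E_k=\sum_{j<k}E_j(1-E_{j+1})$ and $\gamma=q\kappa<1$, estimate (\ref{almost})
gives
\[
\|\Gamma(1-E_k)W\|\le C\beta'\sum_{j<k}(k-j)\gamma^{k-j}\le C\beta' .
\]
Together with (\ref{flat}) and (\ref{almost}) for $j=k$, this yields
\[
c\|W\eta\|-C\beta'\|\eta\|\le\|\Gamma W\eta\|\le C(1+\beta')\|\eta\|,\qquad\eta\in\cK .
\]
Parts (1) and (2) follow.

For (3), fix $L\le k$. Write $\Gamma W=\rho_{y_L}^{-1}U$, where $U$ is $W$ followed by
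$\rho^{-1}$ on the first $k-L$ letters of $s_2$. That weight commutes with $E_L$. So
$\|U\|\le C\kappa^L$, and (\ref{almost}) gives
\[
\|(1-E_L)U\|\le C(k-L+1)\gamma^{k-L},
\]
which tends to $0$ as $k\to\infty$. For all large $k$, depending only on $L$, it
follows from (\ref{flat}) that
$\|E_LU\|\le C\|\rho_{y_L}^{-1}E_LU\|\le C$, with $C$ independent of $L$.

Apply (\ref{block}) to $v'$. It shows that $\alpha(v'_j)$ is a sum of $|x|+1$
operators, one for each factorization $x=x'z$. The blocks of each are those of an
operator $[\Xi]$ as in Proposition~\ref{forget}(2), tensored with operators of norm
at most $C$. By (\ref{compress}) and Proposition~\ref{forget}(2),
\[
\|E_L(\rho_{y_L}^{-2}\ot\alpha(v'_j))E_L\|\le\varepsilon'_x(L),
\]
where $\varepsilon'_x(L)\to0$ depends only on $x$ and $G$. Consequently, for large $k$,
\[
\|\Theta(v'_j)\|\le C\varepsilon'_x(L)+C\kappa^{3L}(k-L+1)\gamma^{k-L}.
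\]
Choosing first $L$ and then $k$ large proves (3).
\end{proof}

\section{Localizing an action at a pure state of the fixed point algebra}\label{local}

A general action need not have any multiplet with $\ell(v)=1$. In this section we
produce such multiplets in a corner of the second dual. The corners are the
endomorphism algebras of the simple objects in the module category of the action
(compare \cite{DY}). We need to control their norms as well as their algebraic
structure, and this is the reason for the next definition.

\begin{Definition}
A {\bf tempered $G$-algebra} is a $C^*$-algebra $A$ together with a dense
$*$-subalgebra $\cA$ and an algebraic coaction of the Hopf $*$-algebra of $G$ on
$\cA$, such that the spaces $\cE_s$ are closed, $E$ is contractive, and
the inequalities of Proposition~\ref{avg} hold.
\end{Definition}

Reduced actions give tempered $G$-algebras. A corner of a tempered $G$-algebra by
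a fixed projection is again tempered.

\begin{Lemma}\label{bidual}
Let $A$ be a tempered $G$-algebra. Let $\widehat\cA\subset A^{**}$ be the span of
the entries of the weak$^*$ closures $\cE_s^{**}$. Then the norm closure
$\widehat A$ of $\widehat\cA$ is a tempered $G$-algebra. Its multiplets are the
elements of the $\cE_s^{**}$, and its fixed point algebra is $(A^G)^{**}$.
\end{Lemma}

\begin{proof}
Multiplication is separately weak$^*$ continuous. So the rules for multiplying and
conjugating multiplets extend to the $\cE_s^{**}$, and so does (\ref{orth}), with
$E^{**}$ in place of $E$. By (\ref{orth}), an element of $\widehat\cA$ has a unique
expression as $\sum_{s,j}v^{(s,j)}_j$ with $v^{(s,j)}\in\cE_s^{**}$. Therefore
$v_j\mapsto\sum_iv_i\ot u^s_{ij}$ defines a coaction on $\widehat\cA$ with the stated
multiplets. Its expectation is the restriction of $E^{**}$.

The conditions $\|\ell(v)\|\le1$ and $\|r(v)\|\le\lambda$ describe the unit ball of
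$\cE_s$ for its embedding into the direct sum of a row space and a column space
over $A$. By Goldstine's theorem, every element of $\cE_s^{**}$ satisfying them is
a weak$^*$ limit of elements of $\cE_s$ satisfying them. By convexity it is also a
strong$^*$ limit of such elements. The inequalities of Proposition~\ref{avg} pass
to bounded strong$^*$ limits.
\end{proof}

Let $\omega$ be a pure state of $A^G$, and let $p\in(A^G)^{**}$ be its support,
which is a minimal projection. Put
\[
\cB=p\widehat\cA p,\qquad B=p\widehat Ap .
\]
Then $B$ is a tempered $G$-algebra with unit $p$ and fixed point algebra $\C p$,
and it contains $pAp$. The state $\varphi=\omega\circ E^{**}$ of $B$ is invariant,
and it is faithful on $\cB$. Its GNS completion carries an ergodic action. By
Boca's theorem \cite{Boca}, the spaces of multiplets of $B$ are therefore finite
dimensional.

On each of these spaces we diagonalize the positive form $r$ with respect to the
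positive form $\ell$. By (\ref{orth}), this gives a basis of multiplets $v$ with
\begin{equation}\label{kms}
\ell(v)=1,\quad r(v)=\lambda,\quad
\varphi(v_jb)=\lambda^{-1}\rho_j\,\varphi(bv_j)\quad(b\in B),
\end{equation}
where $\lambda>0$ depends on $v$ (compare \cite{Boca,BDV}). We call any multiplet
satisfying (\ref{kms}) an \emph{eigenmultiplet}. If $v$ is one, then so is
$\bar v=((\lambda\rho_j)^{-1/2}v_j^*)$, with $\lambda^{-1}$ in place of $\lambda$. A
positive functional on $B$ is called \emph{modular} if it satisfies the last
identity of (\ref{kms}) for all eigenmultiplets.

\begin{Theorem}\label{corner}
The state $\varphi$ vanishes on every proper closed ideal of $B$, and it is the only
modular state of $B$.
\end{Theorem}

\begin{proof}
Suppose first that $\cB$ is finite dimensional. The dual of $G$ is torsion-free
\cite{Voigt,VeVo,AD}. This means that a finite dimensional $C^*$-algebra with an
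action of $G$ is a direct sum of matrix algebras with adjoint actions. As our action
is ergodic, $B$ is a single matrix algebra. Any state has the form
$\varphi(z\,\cdot\,)$, and it is modular only if $z$ is central. This proves the
theorem in the finite dimensional case.

Otherwise there are eigenmultiplets $v^{(m)}$ whose types $s=s(m)$ have lengths
tending to infinity. Replacing $v^{(m)}$ by $\bar v^{(m)}$ where necessary, we may
assume $\lambda\le1$. Fix $\beta_0\le1$ so small that the right side of
Proposition~\ref{avg}(2) is at least $c/2$ when $\ell(v)=1$ and $\beta\le\beta_0$. For
large $m$, choose the factorization $s=s_1s_2$ with the longest $s_2$ for which
$\beta\le\beta_0$. By (\ref{dims}), either $s_1$ is empty or
$\beta>\beta_0\delta^{-2}$. In both cases $|s_2|\to\infty$. Let $\Theta_m$ be the
corresponding maps. Proposition~\ref{avg} and the density of $\cB$ give
\begin{equation}\label{powers}
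c\le\Theta_m(1)\le C,\qquad
\|\Theta_m(b)-\varphi(b)\Theta_m(1)\|\longrightarrow0\quad(b\in B).
\end{equation}
If $b$ lies in an ideal and $\varphi(b)\ne0$, then $\Theta_m(b)$ lies in the ideal and
is invertible for large $m$. This proves the first assertion.

Let $\psi$ be a modular state. In a basis diagonalizing both $g$ and $\rho_s$, we have
\begin{equation}\label{dual}
\psi(\Theta_m(b))=\psi(bD_m),\qquad
D_m=\lambda^{-1}\sum_jg_j\rho_j\,v_j^*v_j=\sum_jg_j\rho_j^2\,\bar v_j\bar v_j^* .
\end{equation}
The operator $g\rho_s^2$ is the compression of $\rho_{s_1}^2\ot1$. Under conjugation
it becomes the compression of $1\ot\rho_{\bar s_1}^{-2}$ to $V_{\bar s}$. Thus $D_m$
is the element $\Theta(1)$ for the multiplet $\bar v$ and the factorization
$\bar s=\bar s_2\bar s_1$, whose parameter is $\beta^{-1}$. If $s_1$ is empty, then
$D_m=1$. If not, then $\beta^{-1}\le\delta^2/\beta_0$. In either case
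$\|D_m\|\le C$, by Proposition~\ref{avg}(1).

The element $D_m$ lies in the centralizer of $\psi$, because each $v_j^*v_j$ does.
Hence
\begin{equation}\label{bounded}
\psi(\Theta_m(b))\le C\psi(b)\qquad(b\ge0).
\end{equation}
With (\ref{powers}) this gives $\psi\ge c\,\varphi$, for every modular state $\psi$.
Let $t\le1$ be the largest number with $\psi\ge t\varphi$. If $t<1$, then
$(\psi-t\varphi)/(1-t)$ is a modular state. It therefore dominates $c\,\varphi$,
contrary to the choice of $t$. So $t=1$ and $\psi=\varphi$.
\end{proof}

\section{Ideals, centers and traces}\label{main}

We can now prove the main results.

\begin{Theorem}\label{ideals}
Let $\alpha$ be a reduced action of $G$ on a $C^*$-algebra $A$. Then every closed
ideal $I$ of $A$ is invariant:
\[
\alpha(I)\subset I\ot C_r(G),\qquad E(I)=I\cap A^G .
\]
\end{Theorem}

\begin{proof}
Let $J=I\cap A^G$, and let $\pi:A\to A/I$ be the quotient map. Suppose that
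$E(b)\notin J$ for some positive $b\in I$. Choose a pure state $\omega$ of $A^G$ that
vanishes on $J$ and has $\omega(E(b))>0$. Form $p$, $B$ and $\varphi$ as in
\S\ref{local}. The map $A^G/J\to A/I$ is injective, so its second dual is injective
too, and $\pi^{**}(p)\ne0$. The kernel of $\pi^{**}$ on $B$ is therefore a proper
ideal. It contains $pbp$, and $\varphi(pbp)=\omega(E(b))>0$. This contradicts
Theorem~\ref{corner}. Hence $E(I)=J$.

For $b\in I$ and $f\in C_r(G)$, put $b_f=(\id\ot h)((1\ot f^*)\alpha(b))$. The
Cauchy--Schwarz inequality gives $b_f^*b_f\le h(f^*f)E(b^*b)$, so $b_f\in I$. The
functionals $h(f^*\,\cdot\,)$ separate the points of $C_r(G)$, and so
$(\pi\ot\id)\alpha(b)=0$. Since $C_r(G)$ is exact \cite{VV,VVV}, it follows that
$\alpha(b)\in I\ot C_r(G)$.
\end{proof}

Centers and traces are treated together. Each gives a formal Fourier series that
commutes with the algebra.

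\begin{Lemma}\label{series}
Let $A$ be a tempered $G$-algebra, and let $z_s\in\cA_s$ be given for all words $s$.
Suppose that

(1). the map $\Psi(b)=\sum_sE(z_sb)$ on $\cA$ extends to a bounded positive map
$A\to A^G$;

(2). $\sum_sE(z_sbb')=\sum_sE(bz_sb')$ for all $b,b'\in\cA$.

\noindent
Then $z_s=0$ for every non-empty $s$.
\end{Lemma}

\begin{proof}
All the sums are finite, by (\ref{orth}). Take $b\in A^G$ and $b'=(z_sb-bz_s)^*$ in
(2). This shows that each $z_s$ commutes with $A^G$. Both the formula for $\Psi$ and
condition (2) extend to $\widehat\cA$, by separate weak$^*$ continuity.

Let $\omega$ be a pure state of $A^G$, with support $p$. Then $z_sp\in\cB$. The
positive functional $\psi=\omega\circ\Psi^{**}$ on $B$ is given on $\cB$ by
$\psi(b)=\sum_s\varphi(z_spb)$. For an eigenmultiplet $v$, condition (2) and
(\ref{kms}) give
\[
\psi(v_jb)=\sum_s\varphi(v_jz_spb)
=\lambda^{-1}\rho_j\sum_s\varphi(z_spbv_j)=\lambda^{-1}\rho_j\,\psi(bv_j).
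\]
So $\psi$ is modular, and by Theorem~\ref{corner} it is a multiple of $\varphi$. For
non-empty $s$ we conclude that
\[
\omega(E(z_sz_s^*))=\psi(pz_s^*)=0 .
\]
As $\omega$ is an arbitrary pure state, $E(z_sz_s^*)=0$, and so $z_s=0$.
\end{proof}

\begin{Theorem}\label{center}
For every action of $G$ on a von Neumann algebra $M$, the center of $M$ is contained
in $M^G$.
\end{Theorem}

\begin{proof}
The norm closure $A$ of the span of the entries of all multiplets of $M$ carries a
reduced action. Let $z\ge0$ be central in $M$, and let $z_s\in\cA_s$ be its spectral
components. Then $\Psi(b)=E(zb)$, and both conditions of Lemma~\ref{series} hold. So
$z$ has the same spectral components as $E(z)$, that is, $z=E(z)$.
\end{proof}

\begin{Theorem}\label{traces}
Let $G$ be of Kac type. For every reduced action of $G$ on a $C^*$-algebra $A$, each
tracial state of $A$ is invariant.
\end{Theorem}

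\begin{proof}
Extend the tracial state $\tau$ normally to $A^{**}$. Let $e$ be the support of its
restriction to $(A^G)^{**}$. Then $N=(A^G)^{**}e$ is a von Neumann algebra on which
$\tau$ is a faithful normal trace. If $v$ is a multiplet of $\widehat A$, then
$v'=ev(1-e)$ is a multiplet with $\ell(v')\in N$ and $\tau(\ell(v'))=\tau(r(v'))=0$.
So $v'=0$. It follows that $e$ is central in $\widehat A$, and $\widehat Ae$ is a
tempered $G$-algebra with fixed point algebra $N$.

Let $\Psi:\widehat Ae\to N$ be the $\tau$-preserving conditional expectation. With
the inner product $E(b^*b')$, each space $\widehat\cA_{\bar s}e$ is a Hilbert
$N$-module. Its module norm is equivalent to the operator norm, by (\ref{orth}), and
it is weak$^*$ closed. So it is self-dual \cite{Pas}. Hence there are
$z_s\in\widehat\cA_se$ with $\Psi(b)=\sum_sE(z_sb)$ on $\widehat\cA e$.

Since all $\rho_j$ equal $1$, (\ref{orth}) shows that $\tau\circ E$ is a trace as
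well. For $b,b'\in\widehat\cA e$ and $f\in N$ we therefore have
\[
\sum_s\tau(E(z_sbb')f)=\tau(bb'f)=\tau(b'fb)
=\sum_s\tau(E(z_sb'fb))=\sum_s\tau(E(bz_sb')f).
\]
This is condition (2) of Lemma~\ref{series}. So $\Psi=E$, and $\tau=\tau\circ E$.
\end{proof}

\begin{Corollary}\label{simple}
If $A^G$ is simple, then $A$ is simple. If $M^G$ is a factor, then $M$ is a factor.
\end{Corollary}

\begin{proof}
For an ideal $I$, the ideal $E(I)=I\cap A^G$ is either $0$ or $A^G$. In the first
case $I=0$, since $E$ is faithful. In the second $I=A$, since $A^G$ contains an
approximate unit of $A$. The other assertion is immediate from
Theorem~\ref{center}.
\end{proof}

This applies in particular to ergodic actions, and so to $C_r(G)$, to $L^\infty(G)$
and to the reduced algebras of all quotient spaces of $G$.

\begin{Corollary}\label{crossed}
(1). For every action of $\widehat G$ on a $C^*$-algebra $D$, the map
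$J\mapsto J\rtimes_r\widehat G$ is a bijection from the invariant ideals of $D$ onto
the ideals of $D\rtimes_r\widehat G$.

(2). For every action of $\widehat G$ on a von Neumann algebra $N$, the center of
$N\rtimes\widehat G$ consists of the invariant central elements of $N$.
\end{Corollary}

\begin{proof}
The dual action of $G$ on $D\rtimes_r\widehat G$ is reduced, and its fixed point
algebra is $D$. Let $I$ be an ideal and let $J=I\cap D$. The action of $\widehat G$
is implemented in the crossed product, so $J$ is invariant and
$J\rtimes_r\widehat G\subset I$. For $b\in I$, Theorem~\ref{ideals} gives
$E(b^*b)\in J$. Hence $b$ maps to zero in $(D/J)\rtimes_r\widehat G$. By exactness of
$\widehat G$ \cite{VV,VVV}, $b\in J\rtimes_r\widehat G$. As
$E(J\rtimes_r\widehat G)=J$, this proves (1). Part (2) is Theorem~\ref{center} for
the dual action.
\end{proof}

\noindent
\emph{Remarks.}
(1). No non-trivial discrete group $\Lambda$ has either property in
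Corollary~\ref{crossed}. If $\Lambda_0$ is a non-trivial cyclic subgroup, then
$\Lambda$ acts transitively on $\Lambda/\Lambda_0$, while the crossed product is
Morita equivalent to the commutative group algebra of $\Lambda_0$.

(2). The assumption $n\ge3$ is necessary. For $n=2$, the quantum group $A_o(F)$ is
some $SU_q(2)$, and the coefficients of $u\ot\bar u$ in $A_u(Q)$ generate some
$SO_q(3)$ \cite{Ba2}. The translation actions on these algebras are ergodic, and
they move both ideals and central elements.

(3). Theorems~\ref{ideals} and~\ref{traces} do not hold for actions on universal
completions, as the counit of the full algebra of $G$ shows. Theorem~\ref{traces}
also fails outside the Kac case. The unique invariant state of an adjoint action on
$B(H_a)$ is then not the trace.

\section{The flow of weights and the types of factors}\label{types}

In this last section we return to the questions of \cite{Wang} about the factors
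that can occur. In the Kac case there is an answer for all actions.

\begin{Theorem}\label{flow}
Let $G$ be of Kac type, and let it act on a von Neumann algebra $M$. Then the center
of the continuous core of $M$ is contained in the center of the core of $M^G$. Thus
the flow of weights of $M$ is a quotient of the flow of weights of $M^G$.
\end{Theorem}

\begin{proof}
Let $\varphi_0$ be a faithful normal semifinite weight on $M^G$, and let
$\varphi=\varphi_0\circ E$. The scaling group of $G$ is trivial, so the modular group
of the invariant weight $\varphi$ commutes with the action \cite{Vaes}. The action
therefore extends to $M\rtimes_{\sigma^\varphi}\R$, fixing the unitaries that
implement $\sigma^\varphi$. Its fixed point algebra there is
$M^G\rtimes_{\sigma^{\varphi_0}}\R$. Now apply Theorem~\ref{center}. The inclusion of
centers that results is equivariant for the dual actions of $\R$.
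\end{proof}

For example, if $M^G$ is a factor of type III$_1$, then so is $M$. If $M^G$ is a
factor that is not of type III$_0$, then $M$ is not of type III$_0$ either.

\begin{Corollary}
Let $G$ be of Kac type and act ergodically on $M$, with invariant state $\varphi$.
If $\varphi$ is a trace, then $M$ is a finite factor. If $\sigma^\varphi$ has period
$2\pi/|\log\lambda|$, where $0<\lambda<1$, then $M$ is a factor of type
$\mathrm{III}_\lambda$. In the remaining case it is a factor of type
$\mathrm{III}_1$.
\end{Corollary}

\begin{proof}
The center of the core is a subalgebra of the group von Neumann algebra of $\R$,
invariant under the dual action. So it is the algebra of a closed subgroup. That
subgroup is $\{t:\sigma_t^\varphi=\id\}$.
\end{proof}

Outside the Kac case $G$ does not act on the core, and we argue directly.

\begin{Theorem}\label{nonkac}
If $G$ is not of Kac type, then every infinite dimensional von Neumann algebra with
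an ergodic action of $G$ is a factor of type $\mathrm{III}$. In particular, $G$ has
no ergodic action on $R$.
\end{Theorem}

\begin{proof}
We begin with a fact about the spectrum of $\rho_w$. Let $\nu_w$ be the distribution
of $\log\rho_w$ on $V_w$ in the state $d_w^{-1}\Tr(\rho_w^{-1}\,\cdot\,)$. We claim
that $\widehat\nu_w(t)\to0$ as $|w|\to\infty$, for almost all small $t$.

The function $\widehat\nu_w$ is a product over the alternating blocks of $w$. For $z$
near $-1$, define $\zeta(z)$, with $|\zeta|>1$, by
$(\zeta+\zeta^{-1})^2=\Tr\rho_a^z\,\Tr\rho_a^{-z}$. By the fusion rules, the trace of
$\rho^z$ on a block of length $m$ is
$(\zeta^{m+1}-\zeta^{-m-1})/(\zeta-\zeta^{-1})$, up to a bounded factor. Let
$\rho_i$ be the eigenvalues of $\rho_a$, put $a_{ij}=\log(\rho_i/\rho_j)$, and let
\[
f(z)=\cosh(2\log\zeta(z))=\frac{n-2}2+\sum_{i<j}\cosh(a_{ij}z).
\]
Not all $a_{ij}$ vanish. For real $z$ the Cauchy--Schwarz inequality gives
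\[
f'^2\le f''\sum_{i<j}\Big(\cosh(a_{ij}z)-\frac1{\cosh(a_{ij}z)}\Big)
<f''\Big(f-\frac1f\Big).
\]
This says that $(\log\zeta)''>0$. Hence $|\zeta(-1+it)|<\zeta(-1)$ for small
$t\neq0$, and the factor belonging to a block of length $m$ decays exponentially in
$m$. Moreover $\rho$ is not scalar on any block, since the quantum dimension of a
block exceeds its dimension. So each factor has modulus less than $1$ for $t$ outside
a countable set. The claim follows.

Now let $M$ be as in the statement, with invariant state $\varphi$. It is a factor
by Corollary~\ref{simple}. Take the maps $\Theta_m$ from the proof of
Theorem~\ref{corner}, with $p=1$, and regard them as normal maps on $M$. By
(\ref{bounded}) and the Schwarz inequality, they are uniformly bounded for the norm
$\|b\|_2=\varphi(b^*b)^{1/2}$. So (\ref{powers}) gives
\[
\|\Theta_m(b)-\varphi(b)\Theta_m(1)\|_2\longrightarrow0\qquad(b\in M).
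\]
Suppose that $M$ is semifinite. Then $\sigma_t^\varphi=\operatorname{Ad}U_t$ for a
strongly continuous unitary group in $M$. Take $b=U_t$. Since $U_t\to1$ as $t\to0$
and $c\le\Theta_m(1)\le C$, there is $t_0>0$ such that
\begin{equation}\label{lower}
\liminf_m|\varphi(U_t^*\Theta_m(U_t))|\ge c/2\qquad(|t|\le t_0).
\end{equation}

By (\ref{kms}), $v_j$ is an eigenvector of $\sigma^\varphi$ with frequency
$\log(\rho_j/\lambda)$, and by (\ref{orth}), $\varphi(v_jv_j^*)=\rho_j/d_s$. The
modulus in (\ref{lower}) is therefore $|\widehat\nu^{(m)}(t)|$, where $\nu^{(m)}$ is
the distribution of $\log\rho_s$ for the positive functional
$d_s^{-1}\Tr((\rho_{s_1}\ot\rho_{s_2}^{-1})P_s\,\cdot\,P_s)$. As
$P_s\le P_{s_1}\ot P_{s_2}$, it follows from (\ref{dims}) that $\nu^{(m)}$ is at most
$C$ times the convolution of $\nu_{s_2}$ with a probability measure.

Let $\chi\ge0$ be a triangle function centered at $0$, with sufficiently small
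support. Its Fourier transform is non-negative, so $\int\chi|\widehat\nu|^2$ is an
increasing function of the positive measure $\nu$. Hence
\[
\int\chi\,|\widehat\nu^{(m)}|^2\le C\int\chi\,|\widehat\nu_{s_2}|^2\longrightarrow0 ,
\]
because $|s_2|\to\infty$. By Fatou's lemma this contradicts (\ref{lower}).
\end{proof}

The argument does not determine the subtype, and it leaves the following question.

\medskip\noindent
{\bf Problem.}
Can $A_u(Q)$ or $A_o(F)$, of size at least three and not of Kac type, act
ergodically on a factor of type $\mathrm{III}_0$?

\end{document}
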